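# RIGIDITY OF $\mathbb Z$-GROUPS

Claude

*Autonomous unpublished manuscript*

> **ABSTRACT:** The commutator subgroup of a nonfibered hyperbolic knot group, regarded as an abstract group, determines the knot up to mirror image. More generally, suppose that the fundamental group $G$ of a finite-volume hyperbolic 3-manifold maps onto $\mathbb Z$ with a kernel $K$ that is not finitely generated. Then every finitely generated extension of $K$ by $\mathbb Z$ is commensurable with $G$. The same holds when $G$ is torsion-free word hyperbolic with no cyclic splitting, provided that $K$ is an increasing union of one-ended groups.

2020 *Mathematics Subject Classification.* Primary 57K10, 20F67; secondary 37B10, 57K32.

**1. Introduction.** Suppose that $\chi:G\to\mathbb Z$ is an epimorphism defined on a finitely presented group, and let $K$ be its kernel. Conjugation by an element $x\in\chi^{-1}(1)$ makes $K$ a *$\mathbb Z$-group*. The basic example is the commutator subgroup of a knot group, which is the fundamental group of the infinite cyclic cover of the knot.

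Much of what has been learned from $K$ uses the action of $x$. That action gives $K/[K,K]$ the structure of the Alexander module. Silver and Williams [**SW96**] showed that it also makes ${\rm Hom}(K,\Sigma)$ a shift of finite type for each finite group $\Sigma$. In [**SW06**] they used these shifts to study the group $K$ itself, and asked how far the commutator subgroup of a nonfibered knot resembles that of a fibered one.

For a fibered knot, $K$ is free and records only the genus. For a nonfibered knot, $K$ is not finitely generated [**St62**]. It has uncountably many subgroups of finite index [**SW09**], [**FV13**], although some indices can be missing [**Bu07**], and it still determines the genus [**FL19**]. We prove that in the hyperbolic case it determines the action of $x$, and with it the knot.

**Theorem 5.4.** Let $k$ be a nonfibered hyperbolic knot in $S^3$, and let $k'$ be any knot. Every isomorphism between the commutator subgroups of their groups extends uniquely to an isomorphism of the knot groups. If such an isomorphism exists, then $k'$ is equivalent to $k$ or to its mirror image.

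**Corollary 5.5.** A hyperbolic knot is determined up to mirror image by the homotopy type of its infinite cyclic cover if and only if it is not fibered.

These results come from a rigidity property of $\mathbb Z$-groups. Write $G_n=\chi^{-1}(n\mathbb Z)$. For a second epimorphism $\chi':G'\to\mathbb Z$, define $K'$ and $G'_n$ in the same way.

**Theorem 5.3.** Let $G$ be a torsion-free lattice in ${\rm PSL}_2(\mathbb C)$, and assume that $K$ is not finitely generated. Then every automorphism of $K$ is conjugation by an isometry of $\mathbb H^3$, and $G$ has finite index in ${\rm Aut}(K)$. If $G'$ is any finitely generated group, then every isomorphism $K'\to K$ extends uniquely to an embedding $G'\to{\rm Isom}(\mathbb H^3)$. This embedding carries some $G'_n$ onto some $G_m$.

The phenomenon is not confined to 3-manifolds. Throughout, one-ended groups are finitely generated.

**Theorem 4.2. (Rigidity)** Let $G$ be a torsion-free word hyperbolic group that does not split over a trivial or infinite cyclic subgroup. Assume that $K$ is not finitely generated and is an increasing union of one-ended subgroups.

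(i) If $G'$ is any finitely generated group with $K'\cong K$, then $G'_n\cong G_m$ for some $m,n\ge1$.

(ii) ${\rm Out}(K)$ has a normal subgroup that is a Markov group, with quotient $\mathbb Z$ or $D_\infty$. In particular, ${\rm Out}(K)$ is either virtually cyclic or uncountable.

Both alternatives in (ii) occur, and the hypothesis of one-endedness cannot be dropped (see Examples 4.3 and 4.4).

For finitely generated normal subgroups with no cyclic splitting, results of this kind follow from the compactness arguments of Paulin [**Pa91**] and Rips and Sela [**RS94**]. For infinitely generated Kleinian groups, Brock, Minsky, Namazi and Souto [**BMNS16**] proved uniqueness of the hyperbolic metric on manifolds assembled with gluing maps of bounded combinatorics and sufficiently large height. Cremaschi [**Cr19**] studied existence of such metrics. Theorem 5.3 places no condition on a gluing map. Knots that share a *finite* cyclic cover were studied by Zimmermann [**Zi07**] and by Boileau, Boyer, Cebanu and Walsh [**BBCW12**]. A theorem of the latter authors supplies the step from Theorem 5.3 to knots.

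Our method was suggested by the use in [**SW06**] of Kitchens' theorem on Markov groups. We show that an automorphism of $K$ can do only finitely many things, up to conjugacy in $G$, to a given finite subset. A large part of ${\rm Out}(K)$ is therefore a shift of finite type. Its periodic points are automorphisms of the groups $G_n$, to which Mostow rigidity applies when $G$ is a lattice.

**2. Markov groups and stiff groups.** An automorphism $\theta$ of a profinite group $C$ is *expansive* if there is an open subgroup $N$ with $\bigcap_{j\in\mathbb Z}\theta^j(N)=1$. Nonzero powers of $\theta$ are then expansive too. We may take $N$ normal. The coordinates
$$d(j)=\theta^j(d)N\qquad(j\in\mathbb Z)$$
identify $C$ with a closed subgroup of $(C/N)^{\mathbb Z}$, and $\theta$ with the shift map.

Kitchens [**Ki87**] proved that such a subgroup, called a *Markov group*, is a shift of finite type in which periodic points are dense. After replacing $N$ by $N\cap\theta^{-1}N\cap\cdots\cap\theta^{-r}N$ for large $r$, we may assume that it is a 1-step shift. Thus two of its sequences that agree at coordinate $0$ can be spliced there.

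The following closing lemma is related to results of Willis [**Wi14**].

**Lemma 2.1.** Let $C$ be a profinite normal subgroup of a topological group $O$. Let $z\in O$, and assume that $\theta(d)=zdz^{-1}$ is expansive on $C$. For every $s\in Cz$ there is an $n\ge1$ such that $s^n$ is conjugate to $z^n$.

**Proof.** The elements $d_i=s^iz^{-i}$ lie in $C$. Choose $i$ and $n\ge1$ such that $d_i$ and $d_{i+n}$ have the same coordinate at $0$, and put $u=d_i^{-1}d_{i+n}$. Then $u(0)=1$ and
$$d_i^{-1}s^nd_i=z^is^nz^{-i}=uz^n.$$
Splicing $u$ with the identity sequence gives $u=u_-u_+$, where $u_-,u_+\in C$ are supported on the negative and positive coordinates, respectively. Define
$$e_-=u_-\,\theta^n(u_-)\,\theta^{2n}(u_-)\cdots,\qquad e_+=\theta^{-n}(u_+)^{-1}\,\theta^{-2n}(u_+)^{-1}\cdots.$$
In each coordinate only finitely many factors are nontrivial, so both products converge. They satisfy $u_\pm\theta^n(e_\pm)=e_\pm$. The element $\theta^n(e_-)$ is supported on negative coordinates, and so commutes with $u_+$. Hence $e=e_-e_+$ satisfies $u\theta^n(e)=e$. Equivalently, $e^{-1}uz^ne=z^n$. ∎

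Actions on trees will be simplicial and without inversions. A subset of a group $H$ is *elliptic* in an $H$-tree if its elements have a common fixed point. It is *universally elliptic in $H$* if it is elliptic in every $H$-tree with abelian (possibly trivial) edge stabilizers. It is then universally elliptic in every group containing $H$.

**Definition 2.2.** A group $K$ is *stiff* if every finite subset of $K$ is universally elliptic in some finitely generated subgroup of $K$.

The subgroup in this definition is allowed to split. We require only that its splittings leave the given subset elliptic.

Call $G$ *negatively curved* if it is a torsion-free word hyperbolic group or a torsion-free lattice in ${\rm PSL}_2(\mathbb C)$. In such a group the centralizer of a nontrivial element is finitely generated abelian. In particular, nonabelian subgroups have trivial centralizers. We will use three known results.

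**(A)** Let $H$ be a one-ended subgroup of a torsion-free word hyperbolic group, and assume that $H$ is not a closed surface group. Then $H$ acts on a *JSJ tree*. Its edge stabilizers are cyclic and universally elliptic in $H$. Each vertex stabilizer is universally elliptic in $H$ or free ([**GL17**], the JSJ theorem for torsion-free CSA groups).

**(B)** For $H$ as in (A), there are only finitely many embeddings of $H$ in a given torsion-free word hyperbolic group, up to conjugation and precomposition with modular automorphisms of $H$. A modular automorphism restricts to a conjugation on each nonfree vertex stabilizer of the JSJ tree. This is the shortening theorem of [**RS94**]; see [**Se09**] or [**WR19**] for finitely generated $H$.

**(C)** Let $R$ be a compact orientable hyperbolizable 3-manifold with incompressible boundary, and let $R_0$ be a component of the complement of its characteristic submanifold. The restrictions to $\pi_1R_0$ of the discrete faithful representations $\pi_1R\to{\rm PSL}_2(\mathbb C)$ are bounded up to conjugacy. This is the first assertion of Thurston's "broken windows only" theorem ([**Th86**], Theorem 0.1). We do not use its second assertion, which is corrected in [**Oh23**].

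**Proposition 2.3.** Let $K$ be a nonabelian stiff subgroup of a negatively curved group $G$, and let $F\subset K$ be finite. The restrictions to $F$ of the embeddings $K\to G$ fall into finitely many classes under conjugation by $G$.

**Proof.** Suppose that a nonabelian subgroup is universally elliptic in a finitely generated subgroup $H$ of $K$. It then lies in a one-ended free factor $H_0$ of $H$. It is universally elliptic in $H_0$, because any $H_0$-tree with abelian edge stabilizers embeds equivariantly in an $H$-tree with abelian edge stabilizers.

Using this observation twice, we find nonabelian one-ended subgroups $P\subset H$ of $K$ such that $F\subset P$ and $P$ is universally elliptic in $H$. The group $H$ is not a closed surface group, for otherwise $P$ would have finite index and would not be universally elliptic.

If $G$ is word hyperbolic, then $P$ lies in a nonfree vertex stabilizer of the JSJ tree of $H$, and (B) gives the conclusion.

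Suppose that $G$ is a lattice. A compact core $R$ of $\mathbb H^3/H$ has incompressible boundary, since $H$ is one-ended. The group $P$ is elliptic in the splitting along the frontier of the characteristic submanifold of $R$. The components of that submanifold have free or abelian fundamental groups, so $P$ is conjugate into the group of a complementary component.

By (C) there is a constant $D$ with the following property. For each embedding $\rho:K\to G$, some point $y\in\mathbb H^3$ is moved a distance at most $D$ by the images of a fixed finite generating set of $P$. Since $\rho(P)$ is nonabelian, $y$ cannot lie arbitrarily deep in a cusp of $G$. After conjugating $\rho$ in $G$, we may therefore assume that $y$ lies in a fixed compact set. Only finitely many elements of $G$ move a point of that set a distance at most $D$. ∎

**3. Recovering the $\mathbb Z$-action.** In this section $G$ is negatively curved, and $K=\ker\chi$ is stiff and not finitely generated. In particular $K$ is nonabelian, so conjugation embeds $G$ in ${\rm Aut}(K)$. We identify $G$ with its image, and write $t$ for the class of $x$ in ${\rm Out}(K)$.

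Give ${\rm Aut}(K)$ the topology of pointwise convergence, and ${\rm Out}(K)$ the quotient topology. For finite $F\subset K$, let ${\rm Fix}(F)$ be the open subgroup of automorphisms that fix $F$ pointwise, and let $V(F)$ be its image in ${\rm Out}(K)$.

**Proposition 3.1.** The group ${\rm Out}(K)$ has an open profinite normal subgroup $C$ with quotient $\mathbb Z$ or $D_\infty$. The image of $t$ in this quotient has infinite order. Conjugation by $t$ is expansive on $C$, so $C$ is a Markov group.

**Proof.** Choose a finite set $F$ that generates a nonabelian subgroup and whose conjugates by powers of $x$ generate $K$.

Let $F'\supset F$ be finite. If two elements of ${\rm Fix}(F)$ have $G$-conjugate restrictions to $F'$, then the conjugating element centralizes $F$, and so the restrictions are equal. By Proposition 2.3, every orbit of ${\rm Fix}(F)$ in $K$ is finite. Since ${\rm Fix}(F)$ is closed in the permutation group of $K$, it is profinite.

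We have $G\cap{\rm Fix}(F)=1$, so $G$ and $K$ are discrete subgroups of ${\rm Aut}(K)$. Proposition 2.3 also provides finitely many automorphisms $\alpha_i$ such that
$${\rm Aut}(K)=\bigcup_i G\,\alpha_i\,{\rm Fix}(F).$$
Thus ${\rm Out}(K)$ is a totally disconnected locally compact group in which $\langle t\rangle\cong\mathbb Z$ is discrete and cocompact. Any such group has a compact open normal subgroup $C$ with quotient $\mathbb Z$ or $D_\infty$ ([**Co18**], Corollary 4.D.2). The intersection $C\cap\langle t\rangle$ is finite, and hence trivial.

Put $F^+=F\cup xFx^{-1}$. Suppose that the class of an automorphism $\alpha$ lies in $t^jV(F^+)t^{-j}$ for every $j$. Then $\alpha$ agrees on $x^jF^+x^{-j}$ with conjugation by some $k_j\in K$. The element $k_j^{-1}k_{j+1}$ centralizes $x^{j+1}Fx^{-j-1}$, so $k_j=k_{j+1}$. Hence $\alpha$ is inner. The open subgroup $C\cap V(F^+)$ therefore shows that conjugation by $t$ is expansive. ∎

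**Theorem 3.2.** Let $G'$ be a finitely generated group, and let $\chi':G'\to\mathbb Z$ be an epimorphism whose kernel is identified with $K$. Then conjugation embeds $G'$ in ${\rm Aut}(K)$, and some $G'_n$ is conjugate there to some $G_m$.

**Proof.** Choose $x'$ with $\chi'(x')=1$, and let $t'$ be its class in ${\rm Out}(K)$. We claim that $t'$ has infinite order modulo $C$.

If not, some positive power $t'^p$ lies in $V(F)$, with $F$ as in the preceding proof. Then an element $y\in G'$ with $\chi'(y)=p$ acts on $K$ as an element of ${\rm Fix}(F)$, and so has finite orbits. Since $G'_p=K\rtimes\langle y\rangle$ is finitely generated, finitely many of these orbits generate $K$. This contradicts our assumption on $K$.

The claim, together with the fact that $K$ has trivial center, shows that $G'$ embeds in ${\rm Aut}(K)$. Its image is the preimage of $\langle t'\rangle$.

Any two elements of infinite order in $\mathbb Z$ or $D_\infty$ have a common nonzero power. Hence $t'^b\in Ct^a$ for some $a>0$ and $b\ne0$. By Lemma 2.1, $t'^{bq}$ is conjugate to $t^{aq}$ for some $q\ge1$. Taking preimages in ${\rm Aut}(K)$, we find that $G'_{|b|q}$ is conjugate to $G_{aq}$. ∎

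**Proposition 3.3.** If $G$ is a lattice in ${\rm PSL}_2(\mathbb C)$, then $C$ is finite, and conjugation identifies ${\rm Aut}(K)$ with the normalizer of $K$ in ${\rm Isom}(\mathbb H^3)$.

**Proof.** The limit set of $K$ is the whole sphere, since $K$ is a nontrivial normal subgroup of a lattice. We can therefore enlarge $F$ to contain four loxodromic elements whose attracting fixed points do not lie on a circle. Then $F$ has trivial centralizer in ${\rm Isom}(\mathbb H^3)$.

Suppose that the class of $\alpha\in{\rm Aut}(K)$ normalizes $\langle t^n\rangle$ for some $n\ge1$. Then $\alpha$ normalizes $G_n$, and so extends to an automorphism of that lattice. By Mostow–Prasad rigidity, $\alpha$ is conjugation by an isometry. If moreover $\alpha\in{\rm Fix}(F)$, then this isometry is the identity.

It follows that the identity is the only periodic point in the open subset $C\cap V(F)$ of the Markov group $C$. Periodic points are dense, so $C\cap V(F)=1$ and $C$ is finite.

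Consequently $\langle t\rangle$ has finite index in ${\rm Out}(K)$, and some $\langle t^n\rangle$ with $n\ge1$ is normal. The Mostow rigidity argument now applies to every $\alpha$. ∎

**4. Word hyperbolic groups.** We next prove that the kernels in Theorem 4.2 are stiff. The idea is that a splitting of a long piece of $K$ can be cut off on both sides and then repeated periodically.

Recall that in a subgroup of a torsion-free word hyperbolic group, each nontrivial element lies in a unique maximal cyclic subgroup, and that subgroup is malnormal.

**Lemma 4.1.** Let $P$ be a one-ended subgroup of a torsion-free word hyperbolic group. There is a positive integer $\nu$ with the following property. Let $T_1,\dots,T_q$ be minimal $P$-trees with cyclic edge stabilizers, and assume that the edge stabilizers of $T_i$ are elliptic in $T_j$ whenever $i<j$. Then the maximal cyclic subgroups of $P$ that contain an edge stabilizer of some $T_i$ form at most $\nu$ conjugacy classes.

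**Proof.** Refine $T_1$ successively by $T_2,\dots,T_q$ ([**GL17**], Proposition 2.2). This is possible because, at each stage, every edge stabilizer fixes an edge in one of the trees already used. We obtain a minimal $P$-tree $T$ with cyclic edge stabilizers that maps equivariantly onto each $T_i$. Every edge stabilizer of $T_i$ therefore contains one of $T$. All of these stabilizers are infinite, since $P$ is one-ended. So it suffices to obtain the bound for $T$.

The edges of $T$ whose stabilizers lie in a given maximal cyclic subgroup form a subtree, called a *cylinder*. The tree of cylinders [**GL11**] is a minimal bipartite $P$-tree. It has one vertex for each cylinder, and one for each vertex of $T$ that lies in more than one cylinder.

An element fixing a path of length 3 in this tree normalizes two distinct maximal cyclic subgroups, and so is trivial. Sela's acylindrical accessibility theorem, in the form proved in [**We02**], now bounds the number of vertex orbits in terms of the rank of $P$. ∎

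**Theorem 4.2.** Let $G$ be a torsion-free word hyperbolic group that does not split over a trivial or infinite cyclic subgroup. Assume that $K$ is not finitely generated and is an increasing union of one-ended subgroups.

(i) If $G'$ is any finitely generated group with $K'\cong K$, then $G'_n\cong G_m$ for some $m,n\ge1$.

(ii) ${\rm Out}(K)$ has a normal subgroup that is a Markov group, with quotient $\mathbb Z$ or $D_\infty$. In particular, ${\rm Out}(K)$ is either virtually cyclic or uncountable.

**Proof.** An infinite profinite group is uncountable. By Proposition 3.1 and Theorem 3.2, it therefore suffices to prove that $K$ is stiff. Suppose that a finite set $F$ is not universally elliptic in any finitely generated subgroup of $K$.

Let $\tau(g)=x^{-1}gx$. Recall from §2 of [**SW06**] that $G$ is an HNN extension with stable letter $x$ and a finitely generated base $B\subset K$. The base can be chosen to contain any given finite subset of $K$, and $K$ is the amalgamated product of the line of groups $B_j=\tau^j(B)$. Choose
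$$F\subset P'\subset B\subset P\subset K,$$
with $P'$ and $P$ one-ended. Put $P_j=\tau^j(P)$, and let $\nu$ be the constant of Lemma 4.1 for $P$.

Exhaust $K$ by one-ended subgroups $H_1\subset H_2\subset\cdots$, each containing $P_j$ for $|j|\le\nu$. An ascending chain of closed hyperbolic surface groups stabilizes, since each proper inclusion reduces the absolute value of the Euler characteristic. As $K$ is not finitely generated, we may assume that no $H_m$ is a closed surface group.

By (A), $P'$ is not elliptic in the JSJ tree of $H_m$, and hence neither is $B$. Choose an edge in the minimal $B$-subtree, and collapse all edges outside its $H_m$-orbit. The resulting $H_m$-tree $S_m$ has one orbit of edges, and $B$ is not elliptic in it. Its edge stabilizers are universally elliptic in $H_m$, and so are elliptic in $S_{m'}$ for $m'\ge m$.

After passing to a subsequence, we may assume that
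$$J=\{\,j: |j|\le\nu,\ P_j\text{ is not elliptic in }S_m\,\}$$
does not depend on $m$. It contains $0$. We claim that $|J|\le\nu$.

For each $j\in J$, apply Lemma 4.1 to the minimal $P_j$-subtrees of the trees $S_m$. Passing to a further subsequence and renumbering, we find a maximal cyclic subgroup $Z_j$ of $P_j$ with the following property. For every $m$, the group $Z_j$ contains the $P_j$-stabilizer of an edge $e_{j,m}$ of the minimal $P_j$-subtree of $S_m$. That stabilizer has finite index in $Z_j$, so $Z_j$ is universally elliptic in $H_1$.

Fix $m$ so large that $H_m$ contains $\tau^i(H_1)$ for $|i|\le2\nu$. In the minimal $P_j$-subtree of $S_m$, collapse all edges outside the $P_j$-orbit of $e_{j,m}$. Regard the result, by means of $\tau^j$, as a minimal $P$-tree $R_j$. Its edge stabilizers are conjugate into $\tau^{-j}(Z_j)$. This group is elliptic in $R_i$ for every $i\in J$, because $\tau^{i-j}(Z_j)$ is universally elliptic in $\tau^{i-j}(H_1)\subset H_m$. So Lemma 4.1 applies to the trees $R_j$.

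It remains to see that the groups $\tau^{-j}(Z_j)$ are pairwise nonconjugate in $P$. Since $S_m$ has one orbit of edges, for $i,j\in J$ there is an $h\in K$ with $Z_i\cap hZ_jh^{-1}\ne1$. If $\tau^{-i}(Z_i)$ and $\tau^{-j}(Z_j)$ are conjugate in $P$, then $Z_i=gZ_jg^{-1}$ for some $g\in G$ with $\chi(g)=j-i$. By malnormality, $g^{-1}h$ lies in the maximal cyclic subgroup of $G$ containing $Z_j$. The map $\chi$ vanishes on that subgroup because it vanishes on $Z_j$. Hence $i=j$, and the claim is proved.

Since $0\in J$, there are integers $a<0<b$ in $[-\nu,\nu]$ that do not belong to $J$. The group $G_{b-a}$ is an HNN extension with base $W=\langle B_a,\dots,B_b\rangle$, stable letter $x^{b-a}$, and associated subgroups $B_a$ and $B_b$. The base acts on $S_m$ without a fixed point, while both associated subgroups are elliptic. We can therefore refine the HNN splitting by this action, and then collapse the HNN edge. The result is a nontrivial splitting of $G_{b-a}$ over cyclic groups.

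Now $G$ is one-ended and is not a surface group. Bowditch [**Bo98**] proved that a one-ended hyperbolic group that is not virtually a surface group splits over a two-ended subgroup if and only if its boundary has a local cut point. The groups $G$ and $G_{b-a}$ have the same boundary. Hence $G$ splits over an infinite cyclic subgroup, contrary to hypothesis. ∎

The condition that $K$ be an increasing union of one-ended groups holds whenever $G$ has a one-ended HNN base with nontrivial associated subgroups. Indeed, each group $\langle B_{-j},\dots,B_j\rangle$ is then one-ended.

**Example 4.3.** Let $D$ be the group of a closed orientable non-Haken hyperbolic 3-manifold. Every action of $D$ on a tree has a fixed point. Choose a malnormal quasiconvex subgroup $U_1*U_2*U_3$ of $D$, with each $U_i$ free of rank 2 (see [**Ka99**]). Let $B$ be the amalgam of three copies of $D$ along $U_3$. Let $G$ be the HNN extension of $B$ that identifies $U_1$ with $U_2$ in the first copy.

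The group $G$ is torsion-free and word hyperbolic [**BF92**]. In a $G$-tree with cyclic edge stabilizers, a nonabelian subgroup fixes at most one vertex. It follows that the three copies of $D$ fix the same vertex, and that the stable letter fixes it too. So Theorem 4.2 applies to the epimorphism $G\to\mathbb Z$ that kills $B$.

For any subset $I\subset\mathbb Z$, there is an automorphism of $K$ that exchanges the second and third copies of $D$ in $B_j$ exactly when $j\in I$. Thus ${\rm Out}(K)$ is uncountable, and most automorphisms of $K$ extend to no $G_n$.

**Example 4.4.** Consider a compact hyperbolic 3-manifold with nonempty totally geodesic boundary. By a theorem of Kielak and Linton [**KL24**], the group $G$ of some finite cover maps onto $\mathbb Z$ with free kernel $K$. The kernel has infinite rank, since $G$ has nonzero Euler characteristic. The group $G$ is word hyperbolic and has no cyclic splitting. However, $K$ is also the kernel of an epimorphism from a free group of rank 2 onto $\mathbb Z$, so conclusion (i) fails.

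**5. Application to 3-manifolds and knots.** Let $G$ be a torsion-free lattice in ${\rm PSL}_2(\mathbb C)$, and assume that $K$ is not finitely generated. By Stallings' theorem, this means that $\chi$ is not induced by a fibration over the circle. We prove that $K$ is stiff, with no further hypothesis.

Remove disjoint open cusp neighborhoods from $\mathbb H^3/G$ to obtain a compact manifold $M$. Its universal cover $\tilde M\subset\mathbb H^3$ is contractible. We call the horospheres that bound it *walls*.

Choose a map $M\to\mathbb R/\mathbb Z$ that induces $\chi$. We take it to be linear on the boundary tori where $\chi$ is nonzero, and a nonzero constant on the others. After a homotopy relative to the boundary, the map is transverse to $0$ and each component of the preimage of $0$ is $\pi_1$-injective. Lift it to a function $h:\tilde M\to\mathbb R$, so that $h(gy)=h(y)+\chi(g)$.

The components of $h^{-1}(\mathbb Z)$ are *sheets*, and the closures of the complementary components are *blocks*. Sheets and blocks are simply connected. They are the edges and vertices, respectively, of a $G$-tree $\mathcal T$.

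A wall $\Pi$ is *flat* if $h$ is constant on it, and *sloped* otherwise. A flat wall lies in one block, and so determines a vertex of $\mathcal T$. A sloped wall meets exactly one sheet at each integer level, and so determines a line in $\mathcal T$. We denote this vertex or line by $\mathcal T(\Pi)$. The stabilizer of $\Pi$ in $K$ is nontrivial and fixes $\mathcal T(\Pi)$ pointwise.

**Lemma 5.1.** There is a positive integer $L$ such that:

(i) a loxodromic element of $G$ preserves fewer than $L$ sheets;

(ii) for distinct sloped walls $\Pi$ and $\Pi'$, the lines $\mathcal T(\Pi)$ and $\mathcal T(\Pi')$ share fewer than $L$ edges;

(iii) if a nontrivial element preserves both a wall $\Pi$ and a sheet, then the corresponding edge lies in the $L$-neighborhood of $\mathcal T(\Pi)$.

**Proof.** The stabilizer $U$ of a sheet is a finitely generated subgroup of $K$. Suppose that it is not geometrically finite. By the tameness and covering theorems [**Ag04**], [**CG06**], [**Ca96**], a finite-index subgroup $U^0$ of $U$ is normal, with quotient $\mathbb Z$, in a finite-index subgroup $G^0$ of $G$. Since $\chi$ induces a nonzero map on $G^0/U^0$, we have $U^0=K\cap G^0$. Then $K$ is finitely generated, a contradiction. So $U$ is geometrically finite.

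(i) The convex hull of the limit set of $U$ meets $\tilde M$ in a $U$-cocompact set. This set lies within some distance $R$ of the sheet. There are finitely many orbits of sheets, so one $R$ serves for all of them. The axis of a loxodromic element contains a point $y$ of $\tilde M$, and every sheet that the element preserves comes within $R$ of $y$. Since $M$ is compact, the number of such sheets is uniformly bounded.

(ii) The stabilizers of $\Pi$ and $\Pi'$ in $K$ fix all of the common edges. They generate a group containing a loxodromic element, so (i) applies.

(iii) The center of $\Pi$ is a parabolic fixed point of $U$, and $U$ has finitely many orbits of such points. Hence the pairs in question form finitely many $G$-orbits. ∎

The next proof includes a version of the incompressibility arguments of Freedman and Freedman [**FF98**] and Cooper and Long [**CL99**]. Here we must control annuli as well as discs.

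**Proposition 5.2.** The group $K$ is stiff.

**Proof.** Let $F\subset K$ be finite. Choose a positive integer $r$ such that the elements of $F$ are represented by based loops in the interior of $\tilde M/K$ on which $|h|<r$. Put $n=r+2L$.

Let $W$ be the component of $\{|h|\le n\}\subset\tilde M/K$ that contains the base point. It is compact. The corresponding component $\tilde W\subset\tilde M$ is a connected union of blocks, and so is simply connected. Thus $H=\pi_1W$ is a finitely generated subgroup of $K$. We show that $F$ is universally elliptic in $H$.

Suppose instead that $F$ is not elliptic in an $H$-tree $T$ with abelian edge stabilizers. By Serre's lemma, some $g\in\langle F\rangle$ has no fixed point in $T$.

By Proposition 2.3.1 of [**CS83**], there is a two-sided incompressible surface $\Sigma$, properly embedded in $W$, with two properties. The group of each component of $\Sigma$ fixes an edge of $T$, and the group of each component of $W\setminus\Sigma$ fixes a vertex. The first property shows that the components of $\Sigma$ are discs, annuli or tori. The second shows that $g$ has no fixed point in the tree dual to the preimage of $\Sigma$ in $\tilde W$.

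Represent $g$ by a loop in the interior of $W$ that is transverse to $\Sigma$ and satisfies $|h|<r$. Lift it to a $g$-invariant bi-infinite path $\ell$. An edge of the axis of $g$ in the dual tree corresponds to a component $A$ of the preimage of $\Sigma$, and $\ell$ crosses $A$ an odd number of times.

Let $Q$ be the stabilizer of $A$ in $H$, and put
$$Y=\partial\tilde M\cup\{|h|\ge r\}.$$
Then $\partial A\subset\partial\tilde W\subset Y$. No nontrivial power of $g$ lies in $Q$, so $\ell$ projects to a proper path in $\tilde M/Q$. This path misses $Y/Q$ and crosses the compact surface $A/Q$ an odd number of times. Hence
$$0\ne[A/Q]\in H_2(\tilde M/Q,\,Y/Q;\,\mathbb Z/2).\tag{$*$}$$
We obtain a contradiction by showing that this class vanishes.

If $A/Q$ is a torus, then $Q$ preserves a wall $\Pi$, and $\Pi/Q\to\tilde M/Q$ is a homotopy equivalence. This contradicts $(*)$. In the other cases $Q$ is trivial or infinite cyclic, so $H_2(\tilde M/Q;\mathbb Z/2)=0$. It then suffices to show that $\partial A/Q$ is null-homologous in $Y/Q$.

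*The boundary of $\tilde W$.* Form a graph $\Lambda$ whose vertices are the sheets at levels $\pm n$. Each sloped wall $\Pi$ gives an edge, joining the two such sheets that it meets. To this edge we associate the segment of $\mathcal T(\Pi)$ between the midpoints of the two corresponding edges of $\mathcal T$. The segment has length $2n$.

Along a reduced path in $\Lambda$, consecutive segments overlap in length less than $L$, by Lemma 5.1(ii). When their concatenation is tightened to a geodesic in $\mathcal T$, a piece of length at least $2n-2L>0$ therefore survives from each segment. In particular, $\Lambda$ has no cycles.

A component of $\partial\tilde W$ is either a flat wall or is assembled from sheets and strips of sloped walls according to a component of $\Lambda$. Hence it is simply connected. This contradicts $(*)$ if $A$ is a disc.

Assume from now on that $A/Q$ is an annulus, with $Q=\langle c\rangle$. A simply connected $c$-invariant subcomplex $E$ of $Y$ has $\pi_1(E/Q)=Q$, and so determines a class $[E]\in H_1(Y/Q;\mathbb Z/2)$. If $E\subset E'$ are two such subcomplexes, then $[E]=[E']$. Let $E_1$ and $E_2$ be the components of $\partial\tilde W$ that contain the two boundary lines of $A$. We must show that $[E_1]=[E_2]$.

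*Case 1: $c$ has no fixed point in $\mathcal T$.* Then $E_i$ is not a flat wall. The element $c$ fixes no vertex of the component of $\Lambda$ belonging to $E_i$, and it inverts no edge because it preserves $h$. So $c$ has an axis in that component. The corresponding concatenation of segments tightens to the axis of $c$ in $\mathcal T$.

For $i=1,2$, we thus obtain a partition of this axis into segments of length at least $2n-2L$. Each segment lies in $\mathcal T(\Pi)$ for a wall $\Pi$ that meets $E_i$. Some segment of the first partition overlaps one of the second in length at least $n-L\ge L$. By Lemma 5.1(ii) the two walls coincide. A wall meets at most one component of $\partial\tilde W$, so $E_1=E_2$.

*Case 2: $c$ has a fixed point in $\mathcal T$.* Then $c$ has no axis in $\Lambda$. Hence $E_i$ contains a $c$-invariant set $D_i$ that is either a sheet at level $\pm n$ or a flat wall. We have $[E_i]=[D_i]$.

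If $c$ is loxodromic, then both $D_i$ are sheets. The smallest path in $\mathcal T$ containing the two corresponding edges is fixed by $c$, and so has fewer than $L$ edges. The union of the blocks along this path is simply connected and $c$-invariant. It contains $D_1$ and $D_2$, and on it $|h|\ge n-L-1\ge r$. Therefore $[D_1]=[D_2]$.

If $c$ is parabolic, then it preserves exactly one wall $\Pi$. We show that $[D_i]=[\Pi]$. If $D_i$ is a wall, then $D_i=\Pi$. If $D_i$ is a sheet, consider the smallest path in $\mathcal T$ that contains its edge and meets $\mathcal T(\Pi)$. This path is fixed by $c$. By Lemma 5.1(iii), the union of its blocks lies in $\{|h|\ge n-L-1\}\subset Y$. The union is simply connected and contains $D_i$. It also contains either $\Pi$ or a $c$-invariant strip of $\Pi$. Hence $[D_i]=[\Pi]$.

In every case $[E_1]=[E_2]$, contradicting $(*)$. ∎

**Theorem 5.3.** Let $G$ be a torsion-free lattice in ${\rm PSL}_2(\mathbb C)$, and assume that $K$ is not finitely generated. Then every automorphism of $K$ is conjugation by an isometry of $\mathbb H^3$, and $G$ has finite index in ${\rm Aut}(K)$. If $G'$ is any finitely generated group, then every isomorphism $K'\to K$ extends uniquely to an embedding $G'\to{\rm Isom}(\mathbb H^3)$. This embedding carries some $G'_n$ onto some $G_m$.

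**Proof.** Propositions 5.2 and 3.3 give the statements about ${\rm Aut}(K)$. By Theorem 3.2, an isomorphism $K'\to K$ extends to an embedding of $G'$ in ${\rm Aut}(K)\subset{\rm Isom}(\mathbb H^3)$. The extension is unique because $K$ has trivial centralizer in ${\rm Isom}(\mathbb H^3)$.

The subgroups $\langle t\rangle$ and $\langle t'\rangle$ of the virtually cyclic group ${\rm Out}(K)$ are infinite, so their intersection has finite index in both. Its preimage is the required group $G_m=G'_n$. ∎

When $G'$ is also a lattice, Mostow–Prasad rigidity shows that the embedding is a conjugation. Thus every homotopy equivalence between nonfibered infinite cyclic covers of orientable finite-volume hyperbolic 3-manifolds is homotopic to an isometry.

For knots we use Theorem 1.7(1) of [**BBCW12**]: *if the complements of two inequivalent hyperbolic knots have a common finite cyclic cover, then both knots are fibered.* In that statement, equivalences and covering maps preserve orientation.

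**Theorem 5.4.** Let $k$ be a nonfibered hyperbolic knot in $S^3$, and let $k'$ be any knot. Every isomorphism between the commutator subgroups of their groups extends uniquely to an isomorphism of the knot groups. If such an isomorphism exists, then $k'$ is equivalent to $k$ or to its mirror image.

**Proof.** Let $G\subset{\rm PSL}_2(\mathbb C)$ and $G'$ be the groups of $k$ and $k'$, and suppose that an isomorphism $K'\to K$ is given.

We first check that $k'$ is hyperbolic. It is neither trivial nor a torus knot, since $K'$ is not finitely generated. If it were a satellite, then $G'$ would be a nontrivial amalgam $A*_{\mathbb Z^2}B$. For $a\in A$ and $b\in B$ outside the amalgamated subgroup, the element $aba^{-1}b^{-1}\in K'$ would have no fixed point in the Bass–Serre tree. This is impossible because $K'\cong K$ is stiff. So $k'$ is hyperbolic, by Thurston's theorem.

Use Theorem 5.3 to regard $G'$ as a lattice in ${\rm Isom}(\mathbb H^3)$, with $K'=K$ and $G'_n=G_m$. By Mostow–Prasad rigidity, $G'\subset{\rm PSL}_2(\mathbb C)$, and the oriented manifold $\mathbb H^3/G'$ is the complement of $k'$ or of its mirror image. Since $k$ is not fibered, the theorem quoted above shows that this knot is equivalent to $k$. Hence $G'=\gamma G\gamma^{-1}$ for some $\gamma\in{\rm PSL}_2(\mathbb C)$.

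It remains to prove that $G'=G$. The element $\gamma$ normalizes $K$, which is the commutator subgroup of both groups. Let $\mu,\lambda\in G$ be a meridian and longitude, acting as translations that fix $\infty$. The stabilizer of $\infty$ in $K$ is $\langle\lambda\rangle$.

Since $G=K\langle\mu\rangle$, the group $K$ acts transitively on the parabolic fixed points of $G$. The point $\gamma(\infty)$ is one of these, because it is fixed by $\gamma\lambda\gamma^{-1}\in K$. After multiplying $\gamma$ on the left by an element of $K$, we may assume that it fixes $\infty$.

Then $\gamma$ normalizes $\langle\lambda\rangle$, and so has the form $z\mapsto\pm z+w$. Consequently $\gamma\mu\gamma^{-1}=\mu^{\pm1}$, and $G'=K\langle\mu\rangle=G$. ∎

**Corollary 5.5.** A hyperbolic knot is determined up to mirror image by the homotopy type of its infinite cyclic cover if and only if it is not fibered.

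**Proof.** The infinite cyclic cover is aspherical, so its homotopy type is equivalent to the isomorphism type of $K$. Theorem 5.4 settles the nonfibered case. A fibered knot of genus $g$ has a free commutator subgroup of rank $2g$, and so does the $(2,2g+1)$ torus knot. ∎

**Example 5.6.** Theorem 5.4 does not extend to all nonfibered knots. The commutator subgroup of a connected sum is the free product of those of the summands. If $k$ is nonfibered, then its connected sums with the trefoil and with the figure-eight knot are nonfibered and have isomorphic commutator subgroups. Their Alexander polynomials differ.

**6. Conclusion.** For a nonfibered hyperbolic knot, the outer class of the automorphism that defines the representation shifts of [**SW96**] is determined, up to inversion, by the group $K$. We close with three questions that our arguments do not answer.

The first concerns the finite quotients studied in [**SW06**].

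**Question 6.1.** Does the profinite completion of the commutator subgroup determine a nonfibered hyperbolic knot up to mirror image?

A freely indecomposable kernel can be locally free, in which case it is not stiff.

**Question 6.2.** Does Theorem 4.2(i) remain true if the hypothesis of one-endedness is weakened to free indecomposability of $K$?

For a link with $d$ components, the commutator subgroup carries an action of $\mathbb Z^d$ by outer automorphisms. Both the splicing in Lemma 2.1 and the tree in §5 are special to $d=1$.

**Question 6.3.** If the complement of a hyperbolic link does not fiber over the circle, does its commutator subgroup determine the complement up to commensurability?
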